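# Total Flow Time on a Fixed Number of Machines: Approximation Scheme, Exact Algorithm and Hardness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study preemptive scheduling of $n$ jobs with release times on $m$ parallel machines, with the objective of minimizing total flow time. The problem has been known to be NP-hard for two machines since 1990. For fixed $m$, it has remained open whether it is strongly NP-hard, and whether its quasi-polynomial approximation scheme can be made polynomial. We answer both questions.

We give a fully polynomial-time approximation scheme (FPTAS) with running time $(n/\varepsilon)^{O(m)}$, even for machines of different speeds. For identical machines and integer data, we compute an optimal schedule in time $(nV)^{O(m)}$, where $V$ is the largest job size. Both algorithms rest on a decomposition of optimal schedules derived from their completion orderings. We also prove that both exponents must grow linearly in $m$ unless the Exponential Time Hypothesis fails.

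## 1 Introduction

The time that a request spends in a computer system is one of the most basic measures of quality of service. On a single processor, its average is minimized by always running the job with the shortest remaining processing time (SRPT) [16]. With several processors this rule is no longer optimal. A long job that is postponed may later be the only job left, and it cannot use the processors that then stand idle. A good schedule must therefore sometimes run a long job while shorter ones wait.

Formally, each job $j$ has a *release time* $r_j$ and a *volume* $v_j$. Jobs may be interrupted and resumed on any machine, but cannot use two machines at once. If $j$ completes at time $C_j$, its *flow time* is $F_j=C_j-r_j$. Minimizing $\sum_jF_j$ is denoted $Pm\,|\,r_j,\mathrm{pmtn}\,|\sum F_j$ for $m$ identical machines and $Qm\,|\,r_j,\mathrm{pmtn}\,|\sum F_j$ for machines of different speeds. For exact optimization, this objective is equivalent to $\sum_jC_j$.

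Du, Leung and Young [10] proved NP-hardness in the ordinary sense for two identical machines. Strong NP-hardness is known when $m$ is part of the input [6, 8]. For fixed $m\ge2$, neither strong NP-hardness nor a pseudo-polynomial algorithm was known.

The approximability of preemptive flow time is among the open problems listed by Schuurman and Woeginger [17]. Leonardi and Raz [15] showed that SRPT has a logarithmic ratio. To our knowledge, this is the best published polynomial-time guarantee even for $m=2$. Bansal [4] gave a $(1+\varepsilon)$-approximation in time $n^{O(m\log n/\varepsilon^2)}$, leaving a polynomial-time scheme open.

### Our contribution

Our main results settle both questions for every fixed $m$. Running times omit factors polynomial in the encoding length.

**Theorem 1.** *For every $\varepsilon\in(0,1]$, a $(1+\varepsilon)$-approximation for $Qm\,|\,r_j,\mathrm{pmtn}\,|\sum F_j$ can be computed in time $(n/\varepsilon)^{O(m)}$.*

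**Theorem 2.** *For integer data, $Pm\,|\,r_j,\mathrm{pmtn}\,|\sum F_j$ can be solved exactly in time $(nV)^{O(m)}$, where $V=\max_jv_j$. In particular, it is not strongly NP-hard for any fixed $m$ unless P = NP.*

Our starting point is the work of Antoniadis, Graafsma, Hoeksma and Vlasiou [1] on flow time plus energy on one speed-scalable processor. They show that their problem stays hard given a priority ordering, but becomes easy given a *completion ordering*. We likewise organize a schedule around its completion ordering, and then show how to search over such orderings.

An exchange argument shows that, in some optimal schedule, each job waits for at most $m-1$ jobs that come later in the ordering. We deduce that the time axis can be split recursively so that the work in every piece is described by $O(m)$ numbers. A dynamic program then searches through all such descriptions.

Our third result shows that the dependence on $m$ is optimal up to the constant in the exponent.

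**Theorem 3.** *Assume the Exponential Time Hypothesis (ETH). There is a $\gamma>0$ such that, for every sufficiently large fixed $m$, the problem $Pm\,|\,r_j,\mathrm{pmtn}\,|\sum F_j$ has no exact algorithm running in time $O((nV)^{\gamma m})$ and no approximation scheme running in time $O((n/\varepsilon)^{\gamma m})$.*

The proof builds on the main gadget of [1], in which a long job that must finish before a late batch of jobs simulates a budget constraint. We use $m-1$ long jobs to simulate $m-1$ budgets at once.

### Further related work

Weighted flow time is strongly NP-hard on one machine [14], so Theorems 1 and 2 do not extend to weights unless P = NP. The weighted problem has a PTAS on one machine [2]. On a constant number of unrelated machines, it has a quasi-polynomial scheme for quasi-polynomially bounded data [3].

Dynamic programs over job sets given by a window of release times and a threshold are familiar from equal-length scheduling [5]. A decomposition into intervals with short descriptions also underlies a recent algorithm for precedence-constrained unit jobs on three machines [18]. The reuse of digit positions in Section 3.1 follows Bringmann, Dürr and Węgrzycki [9].

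## 2 Formal Problem Description and Notation

Jobs have positive volumes and are indexed so that $r_1\le\dots\le r_n$. A machine of speed $s$ processes $s$ units of volume per unit of time, and identical machines have speed 1. An optimal schedule exists, since fixing the order of all release and completion times leaves a linear program.

We mostly work in a discrete model. A *slotted instance* has nonnegative integer release times, integer volumes, and a *capacity* $c_t\in\{0,\dots,m\}$ for each *slot* $t$, that is, each interval $[t,t+1)$. In slot $t$, a *slotted schedule* runs at most $c_t$ distinct released jobs for one unit each.

We write $q_j(t)$ for the volume of $j$ that remains at time $t$. Job $j$ is *alive* in slot $t$ if $r_j\le t<C_j$. It *waits* in slot $t$ if it is alive and does not run.

On identical machines, preemptions at integer times suffice [7]. We need a version of this fact that tolerates a slight overload.

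**Lemma 4.** *Consider a slotted instance and an arbitrary preemptive schedule of its jobs at speed 1. Suppose this schedule has total flow time $F$ and processes at most $c_t+\omega_t$ volume in each slot $t$, where $\omega_t\ge0$. If an integer $K\ge0$ satisfies*
$$F+(K+1)\sum_t\omega_t<K+1,$$
*then some slotted schedule has total flow time at most $K$.*

*Proof.* Build a flow network in which job $j$ has supply $v_j$. It has an arc of capacity 1 to each slot $t$ with $r_j\le t\le\lfloor C_j\rfloor$. This arc costs 1 if $t=\lfloor C_j\rfloor$, and 0 otherwise. Each slot $t$ has two arcs to the sink: one of capacity $c_t$ and cost 0, and an uncapacitated one of cost $K+1$.

The given schedule defines a flow of cost at most $\sum_j(C_j-\lfloor C_j\rfloor)+(K+1)\sum_t\omega_t$. Let $D=\sum_j(\lfloor C_j\rfloor-r_j)\ge0$. By integrality of minimum-cost flows, there is an integral flow whose cost $Y$ satisfies $D+Y<K+1$. It uses no arc of cost $K+1$, so it is a slotted schedule. Its total flow time is at most $D+Y\le K$. ∎

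Taking $c_t=m$, $\omega_t=0$ and $K=\lfloor F\rfloor$ shows that every integer instance on identical machines has an optimal schedule that is slotted.

### 2.1 Completion Orderings and Normal Schedules

To cover machines of different speeds, we consider a more general objective. Given a slotted instance, a horizon $H$ and a nondecreasing function $f$, we minimize $\sum_jf(C_j)$ over slotted schedules that finish by time $H$.

**Definition 5 (Normal schedule).** A slotted schedule is *normal* if there is a linear order $\prec$ on the jobs with the following properties.

- **(N1)** If $i\prec j$, then $C_i\le C_j$.
- **(N2)** If $i<j$ and $i$ is alive in slot $r_j$, then $i\prec j$ if and only if $q_i(r_j)\le v_j$.
- **(N3)** If $i\prec j$ and $j$ runs in a slot in which $i$ waits, then $j$ runs in every later slot in which $i$ runs.

**Lemma 6.** *Every feasible instance has an optimal schedule that is normal.*

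*Proof.* Among the optimal schedules, let $\sigma$ maximize
$$\Phi=\sum_{t=0}^H\sum_jq_j(t)^2.$$
We construct a schedule $\sigma'$ whose alive jobs always have the same multiset of remaining volumes as in $\sigma$.

Keep the alive jobs in a list sorted by nondecreasing remaining volume. At time $t$, insert the newly released jobs in index order, placing job $j$ directly behind all jobs of remaining volume at most $v_j$. Then, for each value $q$, if $\sigma$ runs $h$ jobs of remaining volume $q$ in slot $t$, let $\sigma'$ run the first $h$ such jobs of the list.

The list stays sorted without reordering, and completed jobs leave from its front. The schedule $\sigma'$ is feasible and has the same cost and the same $\Phi$ as $\sigma$. Let $\prec$ be the order in which jobs leave the list. Then (N1) and (N2) hold. Moreover, $q_i(t)\le q_j(t)$ whenever $i\prec j$ and both are alive in slot $t$.

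Suppose that (N3) fails. Then there are jobs $i\prec j$ and slots $t<t'$ such that $j$ runs and $i$ waits in $t$, while $i$ runs and $j$ does not run in $t'$. By (N1), job $j$ is alive in $t'$. Exchange the two units, running $i$ in $t$ and $j$ in $t'$.

The result is feasible and no completion time increases, so it is optimal. At each time in $\{t+1,\dots,t'\}$, a pair $q_i\le q_j$ becomes $(q_i-1,q_j+1)$, and no other remaining volume changes. Thus $\Phi$ increases, a contradiction. ∎

Property (N3) implies that most jobs that stay in the system throughout an interval receive no work in it.

**Lemma 7.** *In a normal schedule, among the jobs that are alive in every slot of an interval, at most $4m$ run in that interval.*

*Proof.* Let $J$ be the set of those that run, and assume $|J|>2m$. Let $J_0$ consist of the first $2m$ jobs of $J$ under $\prec$.

When a job $j\in J\setminus J_0$ runs in the interval, at least $m+1$ jobs of $J_0$ wait. By (N3), job $j$ runs in the last slot of each of them. Each job of $J_0$ shares its last slot with at most $m-1$ other jobs. Hence $(|J|-2m)(m+1)\le2m(m-1)$, and so $|J|\le4m$. ∎

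## 3 Hardness Results

This section proves Theorem 3. The algorithms in Sections 4 and 5 do not depend on it.

### 3.1 Hardness of Exact Interval Cover

An instance of Exact Interval Cover consists of integer demands $b_1,\dots,b_d$ and a set of tasks. Task $e$ has a positive integer weight $a_e$ and an interval $[\alpha_e,\beta_e]\subseteq[1,d]$ with integer endpoints. For a set $S$ of tasks, define
$$\mathrm{load}_\ell(S)=\sum_{e\in S:\ \alpha_e\le\ell\le\beta_e}a_e .$$
The question is whether some $S$ has $\mathrm{load}_\ell(S)=b_\ell$ for all $\ell$. Let $A=\sum_ea_e$. We may assume $0\le b_\ell\le A$, since otherwise the answer is no.

We start from 1-in-3-SAT, where each clause has three literals and exactly one must be true. Under ETH, there is an $\eta>0$ such that formulas with $M$ clauses cannot be decided in time $O(2^{\eta M})$. This follows from the sparsification lemma [13] and the standard linear-size reduction from 3-SAT.

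**Lemma 8.** *For every $d\le M$, a 1-in-3-SAT formula with $M$ clauses can be transformed in polynomial time into an equivalent instance of Exact Interval Cover with $d$ demands and $A\le M\cdot2^{O(M/d)}$.*

*Proof.* Divide the clauses into $d$ groups of size at most $\rho=\lceil M/d\rceil$. Introduce a binary variable for each occurrence of a variable in the formula. Each clause contributes one linear equation to its group.

Next we force consecutive occurrences $x,x'$ of the same variable to be equal. If they lie in the same group, we add $x-x'=0$ to that group. If they lie in groups $u<w$, respectively, we introduce a binary variable $y$, add $x-y=0$ to group $u$, and add $y-x'=0$ to group $w$. Each group now has at most $7\rho$ equations.

Assign each equation a position in $\{0,\dots,14\rho-1\}$. Positions must be distinct within each group, and the two equations containing a variable $y$ must share their position. A greedy assignment achieves this.

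Multiply each equation in position $\chi$ by $3^\chi$, and add up the equations of each group. On binary inputs, the two sides of an original equation differ by at most 2. Hence a summed equation holds exactly when all of its constituents hold.

Each occurrence variable appears in one summed equation, with a nonzero coefficient. Replacing the variable by its complement if necessary, we make this coefficient positive. Each variable $y$ has coefficients $-a$ and $a$ in two equations $u<w$, for some $a>0$.

A variable with coefficient $a$ in equation $w$ only becomes a task of weight $a$ with interval $[1,w]$. A variable $y$ becomes a task of weight $a$ with interval $[u+1,w]$. Let $S$ be the set of variables equal to 1. The left side of equation $w$ is then $\mathrm{load}_w(S)-\mathrm{load}_{w+1}(S)$, where $\mathrm{load}_{d+1}=0$. We therefore let $b_\ell$ be the sum of the right sides of equations $\ell,\dots,d$. There are at most $6M$ tasks, each of weight at most $3^{14\rho}$. ∎

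### 3.2 Simulating Several Budgets

Given an instance of Exact Interval Cover, we construct a slotted instance with $m=d+1$. Set
$$B=\sum_\ell b_\ell,\qquad \kappa_e=a_e(\beta_e-\alpha_e+1),\qquad Z=4d^2A+2A+1 .$$
A *wall* is a sequence of $Z(B+1)$ slots of capacity 0.

- *Packages.* The time axis begins with one package for each task $e$. It consists of $a_e$ *early* slots of capacity $\alpha_e$, then $Z\kappa_e$ slots of capacity 0, then $a_e$ *late* slots of capacity $\beta_e+1$, and finally a wall. A job $e$ of volume $a_e$ is released at the start of the package.
- *Ramp.* Let $T$ be the end of the last package. Starting at $T$, there are $4A$ slots of capacity $i$ for each $i=1,\dots,d$. A final wall follows and ends at time $H$. All later slots have capacity $m$.
- *Long jobs.* There are $d$ long jobs released at time 0, with volumes $g_\ell=G_\ell-G_{\ell-1}$. Here $G_0=0$ and $G_\ell=U_\ell+b_\ell$, where
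$$U_\ell=\sum_ea_e\big(\min\{\ell,\alpha_e-1\}+\min\{\ell,\beta_e+1\}\big)+4A\sum_{i=1}^d\min\{\ell,i\}.$$

The first sum is nondecreasing and concave in $\ell$. The second term has increments $4A(d-\ell+1)$. Since $0\le b_\ell\le A$, we obtain $g_1\ge\dots\ge g_d\ge3A$.

**Lemma 9.** *The Exact Interval Cover instance is a yes-instance if and only if some slotted schedule has total flow time at most $K=dT+Z(B+1)-1$.*

*Proof.* Suppose that each job $e$ uses $x_e$ late slots and $a_e-x_e$ early slots of its package. Let $\varphi_t$ be the capacity left in slot $t$. By the max-flow min-cut theorem, the long jobs can finish before the final wall if and only if $G_\ell\le\sum_{t<H}\min\{\ell,\varphi_t\}$ for all $\ell\le d$.

If all $x_e$ are zero, the sum on the right equals $U_\ell$. Moving one unit of job $e$ from an early slot to a late slot increases it by 1 if $\alpha_e\le\ell\le\beta_e$, and leaves it unchanged otherwise. The condition therefore reads
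$$\sum_{e:\ \alpha_e\le\ell\le\beta_e}x_e\ \ge\ b_\ell\qquad(\ell=1,\dots,d).\tag{1}$$
Note also that $\sum_{e\in S}\kappa_e=\sum_\ell\mathrm{load}_\ell(S)$ for every $S$.

Given a solution $S$, choose $x_e=a_e$ for $e\in S$ and $x_e=0$ otherwise. Then (1) holds, and the total flow time is at most $d(T+4dA)+2A+ZB=K$.

Conversely, take a slotted schedule with total flow time at most $K$. Only $2A$ slots before $T$ have positive capacity, so every long job has flow time at least $T$. If a job $e$ waited through the wall of its package, or a long job through the final wall, the total would be at least $dT+Z(B+1)>K$. Thus the schedule has the form considered above and satisfies (1).

Let $S=\{e:x_e>0\}$. Each job $e\in S$ has flow time at least $Z\kappa_e$, so $\sum_\ell\mathrm{load}_\ell(S)=\sum_{e\in S}\kappa_e\le B$. By (1), we have $\mathrm{load}_\ell(S)\ge b_\ell$ for all $\ell$. Hence equality holds for every $\ell$. ∎

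### 3.3 Removing the Capacities

We now replace the missing capacity by streams of small jobs on $m$ identical machines. Let $L=2m(K+1)^3H^2$. For each slot $t<H$, release $m-c_t$ jobs of volume $1/L$ at each of the times $t,t+1/L,\dots,t+(L-1)/L$. Let $W=\sum_{t<H}(m-c_t)$ be their total volume.

**Lemma 10.** *The new instance has a schedule of total flow time at most $K+W$ if and only if the slotted instance has one of total flow time at most $K$.*

*Proof.* Given a slotted schedule, run each small job immediately upon release. This adds $W$ to the total flow time.

Conversely, consider a schedule of total flow time at most $K+W$. Each small job has flow time at least $1/L$. Hence the original jobs have total flow time at most $K$, and the sum of $F_j-1/L$ over the small jobs is also at most $K$.

Fix an integer $t$. Let $\omega$ be the volume that remains at time $t$ of the small jobs released before $t$. Each of these jobs satisfies $F_j-1/L\ge C_j-t$, and at least $L(\omega-mx)$ of them are unfinished at time $t+x$. Therefore
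$$K\ge\int_0^{\omega/m}L(\omega-mx)\,dx=\frac{L\omega^2}{2m},$$
which gives $\omega<1/((K+1)H)$.

Thus the original jobs receive less than $c_t+1/((K+1)H)$ volume in each slot $t<H$, and at most $c_t=m$ in later slots. Lemma 4 yields the required slotted schedule. ∎

*Proof of Theorem 3.* Fix $m$ and apply Lemmas 8–10 with $d=m-1$. Multiply all times and volumes by $L$ to make them integers. The number of jobs, the largest volume, the threshold $K'=L(K+W)$ and the construction time are all $(mA)^{O(1)}$, with an absolute constant in the exponent.

An exact algorithm with running time $O((nV)^{\gamma m})$ would therefore decide the formula in time $2^{O((\gamma+1/m)M)}\cdot\mathrm{poly}(M)$. For small $\gamma$ and large $m$, this contradicts ETH.

The optimum is an integer by Lemma 4. An approximation with $\varepsilon=1/(2K')$ thus also decides whether it is at most $K'$, and the same calculation applies. ∎

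## 4 A Dynamic Program for Slotted Instances

This section proves the following theorem, from which both algorithms follow.

**Theorem 11.** *Given a slotted instance, a horizon $H$ and a nondecreasing function $f$, a slotted schedule minimizing $\sum_jf(C_j)$ can be computed in time $(nVH)^{O(m)}$.*

For the analysis, fix a normal optimal schedule and its order $\prec$. All times in this section are integers in $[0,H]$.

### 4.1 Records

Sort the jobs by volume, breaking ties by index, and call a job's position its *rank*. By (N2), jobs that are alive at the same time and have not yet been processed are ordered under $\prec$ by rank. A *box* is the set of jobs whose release times lie in a given interval and whose ranks lie in a given interval.

**Definition 12 (Record).** The *record* $R(a,b)$ assigns to each job $j$ a pair $(x_j,z_j)$. Here $x_j$ is the volume of $j$ processed in $[a,b)$. We set $z_j=1$ if $a<C_j\le b$, and $z_j=0$ otherwise.

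Records are additive: $R(a,b)=R(a,u)+R(u,b)$ for $a\le u\le b$. We describe them using two kinds of *atoms*.

- A *box atom* assigns $(v_j,1)$ to each job $j$ of a box and $(0,0)$ to all other jobs.
- A *job atom* assigns a pair in $\{0,\dots,v_j\}\times\{0,1\}$ to one job $j$ and $(0,0)$ to all others.

Let $\|R\|$ be the least number of terms in an expression of $R$ as a sum of atoms with signs $\pm1$. Clearly $\|R\pm R'\|\le\|R\|+\|R'\|$. Restricting $R$ to a box, by setting all other entries to $(0,0)$, does not increase $\|R\|$. This is because an intersection of boxes is a box.

### 4.2 Checkpoints

Relative to a time $a$, call job $j$ *old* if $r_j\le a$ and *new* otherwise.

**Definition 13 (Checkpoint).** A time $u\ge a$ is a *checkpoint for $a$* if the restriction $R'$ of $R(a,u)$ to the new jobs satisfies $\|R'\|\le2m$.

For $a<H$, the times $a$, $a+1$ and $H$ are checkpoints for $a$. On the new jobs, $R(a,u)$ agrees with $R(0,u)$. By restriction, a checkpoint $u$ for $a$ is therefore also a checkpoint for every $a'\in[a,u]$.

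The next lemma is the core of the argument. It finds a checkpoint during the execution of any old job.

**Lemma 14.** *Let job $k$ be alive in slot $a$, and let $t_1\ge a$ be the first slot from $a$ onward in which $k$ runs. Then there is a checkpoint $u$ for $a$ with $t_1\le u<C_k$.*

*Proof.* Put $t_0=a$ and $k_1=k$. Given $k_i$ and $t_i$, stop if no job preceding $k_i$ under $\prec$ waits in slot $t_i$. Otherwise, let $k_{i+1}$ be the last such job under $\prec$, and let $t_{i+1}>t_i$ be the next slot in which it runs.

This produces jobs $k_1\succ\dots\succ k_\ell$. Set $u=t_\ell$. Each $k_i$ waits throughout $[t_{i-1},t_i)$ and runs in $t_i$. Repeated application of (N3) gives:

$$\text{if } j\succeq k_h \text{ and } j \text{ runs in slot } t_h,\text{ then } j \text{ runs in slot } u.\tag{2}$$

In particular, all of $k_1,\dots,k_\ell$ run in slot $u$. Hence $\ell\le m$ and $t_1\le u<C_k$.

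Jobs released after $u$ have entry $(0,0)$ in $R(a,u)$. Consider a job $j$ with $t_{i-1}<r_j\le t_i$ that does not run in slot $u$. Let $\theta_i=q_{k_i}(t_i)$, which also equals $q_{k_i}(r_j)$. By (N2), we have $j\prec k_i$ if and only if $v_j<\theta_i$.

*Case 1: $v_j\ge\theta_i$.* Suppose that $j$ runs in a slot $t<u$. Then $t\in[t_{h-1},t_h)$ for some $h\ge i$. The job $k_h\preceq k_i\prec j$ waits in $t$. By (N3), job $j$ runs in $t_h$, and by (2) it runs in $u$. This is a contradiction, so the entry of $j$ is $(0,0)$.

*Case 2: $v_j<\theta_i$.* Suppose that $j$ is alive in slot $u$, and let $h\ge i$ be the largest index with $j\prec k_h$. We cannot have $h=\ell$, because no job preceding $k_\ell$ waits in $u$. Also $j\ne k_{h+1}$, since $j$ does not run in $u$. Hence $k_{h+1}\prec j\prec k_h$.

Job $j$ is alive in slot $t_h$, so by the choice of $k_{h+1}$ it runs there. Since $k_{h+1}$ waits in that slot, (N3) shows that $j$ runs in $t_{h+1}$. By (2) it runs in $u$, again a contradiction. Thus $j$ is complete by time $u$, and its entry is $(v_j,1)$.

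On the new jobs, $R(a,u)$ therefore agrees with the sum of the atoms of the $\ell$ disjoint boxes
$$\{j:\ t_{i-1}<r_j\le t_i,\ v_j<\theta_i\},$$
except on the at most $m$ jobs that run in slot $u$. Each exception is corrected by adding or subtracting one job atom. This uses at most $2m$ atoms in total. ∎

**Lemma 15.** *If $u<u'$ are consecutive checkpoints for $a$, then $\|R(u,u')\|\le12m$.*

*Proof.* We have $R(u,u')=R(a,u')-R(a,u)$, so $4m$ atoms describe its restriction to the new jobs. It remains to show that at most $8m$ old jobs run in $[u,u')$.

Old jobs that complete after $u'$ are alive throughout $[u,u')$. By Lemma 7, at most $4m$ of them run there.

Old jobs that complete in $(u,u']$ are alive throughout $[a,u+1)$. If there were more than $4m$ of them, then by Lemma 7 one of them, say $k$, would not run in $[a,u+1)$. Lemma 14 would give a checkpoint $u''$ with $u<u''<C_k\le u'$. This contradicts the choice of $u$ and $u'$. ∎

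### 4.3 Decomposing the Schedule

Call a nonempty interval $[a,b)$ a *block* if $b$ is a checkpoint for $a$ and $\|R(a,b)\|\le12m$. The interval $[0,H)$ is a block, because its record is a single box atom.

**Lemma 16.** *Let $[a,b)$ be a block with $b-a\ge2$, and let $a=u_0<\dots<u_h=b$ be all checkpoints for $a$ in $[a,b]$. Then:*

1. *every $[u_{i-1},u_i)$ is a block that is shorter than $[a,b)$;*
2. *$\|R(a,u_i)\|\le30m$ for every $i$.*

*Proof.* The time $u_i$ is a checkpoint for $a$ and hence for $u_{i-1}$. By Lemma 15, the interval $[u_{i-1},u_i)$ is a block. It is shorter than $[a,b)$ because $u_1=a+1<b$.

For the second claim, let $u=u_i$. The restriction of $R(a,u)$ to the new jobs needs at most $2m$ atoms, so we consider the old jobs.

Express $R(a,b)$ using at most $12m$ atoms, and let $X$ be the set of jobs that occur in its job atoms. For $j\notin X$, the entry of $R(a,b)$ is an integer multiple of $(v_j,1)$. It is therefore $(0,0)$ or $(v_j,1)$. In the first case, the entry of $R(a,u)$ is also $(0,0)$.

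Let $Y$ be the set of old jobs outside $X$ with entry $(v_j,1)$. These jobs are alive and unprocessed at time $a$, so $\prec$ orders them by rank. By (N1), there is a $\mu$ such that the jobs of $Y$ completed by time $u$ are exactly those of rank at most $\mu$. The other jobs of $Y$ are alive throughout $[a,u)$. By Lemma 7, at most $4m$ of them run there.

Let $R'$ be the restriction of $R(a,b)$ to the box of old jobs with rank at most $\mu$. Then $\|R'\|\le12m$. On the old jobs, $R(a,u)$ differs from $R'$ in at most $|X|+4m\le16m$ entries. Up to sign, each difference is an entry of $R(a,u)$ or of $R(u,b)$, so one job atom corrects it. Altogether, $\|R(a,u)\|\le2m+12m+16m=30m$. ∎

### 4.4 The Algorithm

Let $\mathcal R$ be the set of vectors $R=(x_j,z_j)_j$ with $x_j\in\{0,\dots,v_j\}$, $z_j\in\{0,1\}$ and $\|R\|\le30m$. There are $O(n^4+nV)$ atoms, and they depend only on the input. Hence $\mathcal R$ can be listed in time $(nV)^{O(m)}$.

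For $0\le a<b\le H$ and $R\in\mathcal R$, we compute a value $D(a,b,R)$, in order of increasing $b-a$.

*Single slots.* Set $D(a,a+1,R)=f(a+1)\sum_jz_j$ if the following conditions hold, and $D(a,a+1,R)=\infty$ otherwise:

- $z_j\le x_j\le1$ for all $j$;
- $x_j=0$ whenever $r_j>a$;
- $\sum_jx_j\le c_a$.

*Longer intervals.* Set
$$D(a,b,R)=\min\{D(a,u,R')+D(u,b,R'')\}.$$
The minimum ranges over $a<u<b$ and $R',R''\in\mathcal R$ such that $R'+R''=R$, and $x''_j=0$ whenever $z'_j=1$.

*Proof of Theorem 11.* The table is computed in time $(nVH)^{O(m)}$. Let $R^*=(v_j,1)_j$. We show that $D(0,H,R^*)$ is the optimal cost.

Suppose this value is finite, and unfold the recurrence down to single slots. This gives a schedule that respects release times and capacities and processes exactly $v_j$ units of each job $j$. Each job has $z_j=1$ in exactly one slot. It runs in that slot, and the condition on $R'$ and $R''$ prevents it from running later. The schedule therefore has cost $D(0,H,R^*)$.

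For the other direction, consider the fixed normal optimal schedule. We prove by induction on length that every block $[a,b)$ satisfies
$$D(a,b,R(a,b))\le\sum_{j:\ a<C_j\le b}f(C_j).\tag{3}$$
This is immediate for a single slot. For a longer block, take the checkpoints of Lemma 16. By induction, (3) holds for every $[u_{i-1},u_i)$.

The records of these intervals, and of all prefixes $[a,u_i)$, belong to $\mathcal R$. For $i=2,\dots,h$, the recurrence may therefore combine $[a,u_{i-1})$ with $[u_{i-1},u_i)$. This proves (3) for each prefix, and finally for $[a,b)$. Applying (3) to $[0,H)$ completes the proof. ∎

## 5 The Exact Algorithm and the Approximation Scheme

*Proof of Theorem 2.* Running the jobs on one machine in order of release gives total flow time at most $n^2V$. Split the instance wherever consecutive release times differ by more than $n^2V$. An optimal schedule of each part ends before the next part begins, so the parts can be solved separately.

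After shifting its first release time to 0, a part needs a horizon of at most $2n^3V$. By Lemma 4, it has an optimal schedule that is slotted. Apply Theorem 11 with $c_t=m$ and $f(t)=t$. ∎

For different speeds we use a classical result [11, 12]. Volumes $y_1\ge y_2\ge\dots$ can be processed preemptively within time $\delta$ on machines of speeds $s_1\ge\dots\ge s_m$ if and only if
$$y_1+\dots+y_k\le\delta\,(s_1+\dots+s_{\min\{k,m\}})\quad\text{for all }k.\tag{4}$$
When (4) holds, such a schedule can be found in polynomial time.

*Proof of Theorem 1.* Rescale so that the largest speed $s_1$ and the largest volume both equal 1. Then $1\le\mathrm{OPT}\le n^2$. Split the instance wherever consecutive release times differ by more than $2n^2$.

It suffices to solve each part with an additive error of at most $\varepsilon/n$ times its number of jobs. Each resulting schedule has total flow time at most $2n^2$, so these schedules do not overlap. Their union costs at most $\mathrm{OPT}+\varepsilon\le(1+\varepsilon)\mathrm{OPT}$. Fix one part and shift its first release time to 0.

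*Rounding.* Let $N=\lceil4n^3/\varepsilon\rceil$. Round release times up to multiples of $1/N$ and volumes up to multiples of $1/N^2$. Round each speed $s_i$ down to $\nu_i/N$ with $\nu_i$ an integer, so that $\nu_1=N$. Any schedule for the rounded instance yields one for the original instance with no later completion times.

Conversely, take an optimal schedule of the original part and delay it by $1/N$. With the rounded speeds and volumes, job $j$ lacks at most $1/N^2+F_j/N$ volume. At the point where $j$ used to complete, suspend the schedule and finish $j$ on the fastest machine. Then round each completion time up to a multiple of $1/N$, and call the result $\hat C_j$. Since $\sum_jF_j\le n^2$,
$$\hat C_j-C_j\le\frac2N+\frac n{N^2}+\frac{n^2}N\le\frac{4n^2}N\le\frac\varepsilon n .$$
In particular, $\hat C_j\le2n^3$.

*The slotted instance.* Divide time into *steps* of length $1/N$, and measure volume in units of $1/N^2$. Machine $i$ then processes $\nu_i$ units per step. Represent each step by $N$ consecutive slots, and give the $\ell$-th of them capacity $|\{i:\nu_i\ge\ell\}|$. Release each job at the first slot of the step that begins at its rounded release time. Let $H=2n^3N^2$ and $f(t)=\lceil t/N\rceil/N$. Thus a job is charged the end time of the step in which it completes.

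*From schedules to slots.* Suppose the modified schedule runs job $j$ on machine $i$ for a fraction $y_{ij}$ of some step. Assign $\sum_{i:\nu_i\ge\ell}y_{ij}\le1$ units of $j$ to the $\ell$-th slot of that step. This respects the capacities and gives $j$ its $\sum_i\nu_iy_{ij}$ units.

By integrality of network flows, there is an integral assignment that uses only job–slot pairs used by this fractional one. Hence the optimum of the slotted instance is at most $\sum_j\hat C_j$.

*From slots to schedules.* In a slotted schedule, any $k$ jobs together receive at most
$$\sum_{\ell=1}^N\min\big\{k,\,|\{i:\nu_i\ge\ell\}|\big\}=\nu_1+\dots+\nu_{\min\{k,m\}}$$
units in one step. By (4), the work of each step can be carried out within that step on the rounded machines. The resulting total completion time is at most the slotted cost.

Solving the slotted instance by Theorem 11 therefore gives the required additive error. Its volumes are at most $N^2$ and its horizon is $2n^3N^2$, so the running time is $(n/\varepsilon)^{O(m)}$. ∎

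## 6 Discussion and Future Work

For every fixed number of machines, preemptive total flow time admits an FPTAS, and on identical machines it can be solved in pseudo-polynomial time. A polynomial-time exact algorithm would imply P = NP [10]. Under ETH, the exponents of both algorithms have the right order of growth in $m$. We have not tried to optimize their constants.

Our proof uses migration, and it uses the fact that two jobs with equal remaining volume are interchangeable. It therefore does not cover schedules without migration, weighted jobs or unrelated machines. It would be interesting to know whether an approximate form of Lemma 14 holds in those settings. Theorem 3 also leaves room for an approximation scheme with running time $g(m,\varepsilon)\cdot n^{O(1)}$.
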